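\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=30mm]{geometry}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\mm}{\mu_{\max}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\li}{li}

\begin{document}

\title[Decay of correlations in nonpositive curvature]{Exponential decay of correlations for geodesic flows on nonpositively curved surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the geodesic flow of a closed orientable surface of genus at least two and nonpositive curvature. Combining the Birkhoff cone method with an oscillatory integral estimate on the circle at infinity, we show that the correlations of H\"older observables decay exponentially for the measure of maximal entropy, and that the prime geodesic theorem holds with an exponentially small relative error. Nothing is assumed about the set where the curvature vanishes.
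\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the speed of mixing of the geodesic flow on a surface whose curvature is allowed to vanish. Let $M$ be a closed orientable surface of genus at least two with a smooth metric of curvature $K\le0$, and let $g_t$ be the geodesic flow on the unit tangent bundle $SM$. Knieper \cite{Kn} proved that this flow has a unique measure of maximal entropy $\mm$. The correlation function of two observables $\Phi,\Psi$ is
\[
\int\Phi\cdot\Psi\circ g_t\,d\mm-\int\Phi\,d\mm\int\Psi\,d\mm .
\]
We prove that it decays exponentially when $\Phi$ and $\Psi$ are H\"older continuous. We also count closed geodesics with an exponentially small relative error.

For $K<0$ these are theorems of Dolgopyat \cite{Do} and of Pollicott and Sharp \cite{PS}. Tsujii and Zhang \cite{TZ} proved exponential mixing for all smooth topologically mixing Anosov flows in dimension three. As soon as $K$ vanishes along one complete geodesic, the flow is no longer Anosov \cite{Eb}. In this generality $\mm$ is known to be mixing \cite{Bab} and Bernoulli \cite{LLS}, many other equilibrium states are unique \cite{BCFT}, and the asymptotic count $e^{hT}/(hT)$ of closed geodesics was obtained by Ricks \cite{Ri} and by Climenhaga, Knieper and War \cite{CKW}. These results come without rates. To our knowledge, it has remained open whether the theorems of Dolgopyat and of Pollicott and Sharp hold for every nonpositively curved metric. For the Liouville measure, polynomial upper bounds are known on a class of surfaces with one degenerate closed geodesic \cite{LMM}. Exponential mixing without uniform hyperbolicity is also known for measures of maximal entropy and other equilibrium states of $C^\infty$ surface diffeomorphisms \cite{BCS,LY}, where there is no neutral direction to deal with.

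For the untwisted transfer operator we use a cone argument like that of Liu \cite{Liu} for Anosov systems driven by an external force. There, an observable belongs to a Birkhoff cone if its averages on local stable leaves are positive and vary in a controlled way from leaf to leaf. Topological mixing makes the image of this cone have finite diameter, whatever the force does. We code geodesics by a subshift of finite type whose one-sided sequences label the local stable leaves. Each occurrence of one fixed word drives the geodesic through negative curvature, whatever happens before and after. We measure the distance between two leaves by the number of occurrences that they share. The corresponding cone has an image of finite diameter, although the roof function need not be H\"older continuous. This produces $\mm$ and a spectral gap.

The cone does not detect the flow direction, so the transfer operators twisted by a large frequency need a further argument. We reduce them to an oscillatory integral whose phase is the Gromov product on the circle at infinity. On most small boxes this phase is bilinear up to a negligible error, and we estimate the bilinear integral one digit at a time. No smoothness of the horocycle foliations and no doubling property of the measure are used.

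The cone method goes back to Birkhoff \cite{Bi}. It was developed for hyperbolic maps by Liverani \cite{L1} and Viana \cite{Vi}, and the shape of our cone is taken from \cite{L2}. The high frequency estimate that we aim at is Dolgopyat's \cite{Do}, and the bilinear approximation of the phase is analogous to the one in \cite{L3}. Proposition \ref{prop:osc} is a variant of the fractal uncertainty principle of Dyatlov and Jin \cite{DJ}. It follows their induction on scales, arranged as in the fast Fourier transform. Non-concentration at most scales, in place of all scales, appears in the work of Khalil \cite{Kh}. The count of periodic orbits uses an approximation due to Ruelle and then follows \cite{PS}.

Section \ref{sec2} fixes the setting and states the theorem. Section \ref{sec3} contains the coding, the geometric estimates and the oscillatory integral. The theorem is proved in Section \ref{sec4}. The Appendix gives an example and recalls Birkhoff's inequality.

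\section{Setting and Main Result}\label{sec2}

\subsection{Nonpositively curved surfaces}
Let $M$ be a closed connected orientable $C^\infty$ Riemannian surface of genus at least two with $K\le0$. After rescaling, $-1\le K\le0$. Write $M=\Gamma\backslash\widetilde M$, where $\widetilde M$ is the universal cover, and fix $o\in\widetilde M$. Geodesics have unit speed and balls are closed. The following facts are standard \cite{Bal,BH,HI}.

The distance between two geodesics of $\widetilde M$ is a convex function of time. The space $\widetilde M$ is Gromov hyperbolic and its boundary $\partial\widetilde M$ is a circle. Any two distinct boundary points are joined by a geodesic, and two geodesics with the same endpoints bound a flat strip. The Busemann cocycle
\[
\beta_\eta(p,q)=\lim_{z\to\eta}\big(d(p,z)-d(q,z)\big)
\]
is continuous in $(\eta,p,q)$. As a function of $q$ it is concave and $C^2$, and its gradient is the unit vector pointing to $\eta$. Its Hessian has eigenvalue $0$ along the gradient and $-U(q,\eta)$ in the orthogonal direction, where $U(q,\eta)\in[0,1]$ is the curvature of the horocycle. For $\xi\ne\eta$, twice the Gromov product is
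\begin{equation}\label{eq:G}
G_p(\xi,\eta)=\max_{q\in\widetilde M}\big(\beta_\xi(p,q)+\beta_\eta(p,q)\big).
\end{equation}
The maximum is attained on every geodesic from $\xi$ to $\eta$, and
\begin{equation}\label{eq:Gbase}
G_{p'}(\xi,\eta)=G_p(\xi,\eta)+\beta_\xi(p',p)+\beta_\eta(p',p).
\end{equation}

For a geodesic $c$, let $J_c$ solve $J''+K(c(t))J=0$ with $J(0)=0$ and $J'(0)=1$. Then $t\le J_c(t)\le\sinh t$ for $t\geq0$, and
\begin{equation}\label{eq:ubound}
0\le J_c'/J_c\le2\quad\text{on }[1,\infty).
\end{equation}
If $c_\varphi$ are the geodesics issued from one point and $J_\varphi=J_{c_\varphi}$, the metric in polar coordinates is $dt^2+J_\varphi(t)^2d\varphi^2$. The function $u=J_c'/J_c$ solves the Riccati equation $u'+u^2+K=0$. So does $U(c(t),\eta)$ when $c(-\infty)=\eta$. If $u,\tilde u\ge0$ are solutions along $c,\tilde c$ on $[s,t]$, subtracting the two equations and using that $K$ is Lipschitz gives
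\begin{equation}\label{eq:ric}
|u-\tilde u|(t)\le e^{-\int_s^tu}\,|u-\tilde u|(s)+C\int_s^td(c(\tau),\tilde c(\tau))\,d\tau .
\end{equation}
For $u=J_c'/J_c$ and $\tilde u=J_{\tilde c}'/J_{\tilde c}$ one may take $s=0$ and omit the first term.

\subsection{The measure of maximal entropy}
Let $h_{\rm top}$ be the topological entropy of $g_t$. By Manning's theorem \cite{Ma}, it is the exponential growth rate of $\#\{\gamma\in\Gamma:d(o,\gamma o)\le T\}$. By Knieper's theorem \cite{Kn}, exactly one invariant probability measure $\mm$ has entropy $h_{\rm top}$, and it is ergodic.

A free homotopy class may contain a whole cylinder of closed geodesics, all of the same length. We therefore let $\pi(T)$ be the number of primitive free homotopy classes of oriented closed curves whose closed geodesics have length at most $T$.

\subsection{Main result}

\begin{theorem}\label{main}
Let $M$ be a closed connected orientable $C^\infty$ Riemannian surface of genus at least two and nonpositive curvature.
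\begin{enumerate}
\item For every $\kappa\in(0,1]$ there are $C,\omega>0$ such that, for all $\Phi,\Psi\in C^{0,\kappa}(SM)$ and $t\ge0$,
\[
\left|\int\Phi\cdot\Psi\circ g_t\,d\mm-\int\Phi\,d\mm\int\Psi\,d\mm\right|
\le Ce^{-\omega t}\|\Phi\|_{C^{0,\kappa}}\|\Psi\|_{C^{0,\kappa}}.
\]
\item There is $\omega>0$ such that, with $\li(y)=\int_2^ydt/\log t$,
\[
\pi(T)=\li\big(e^{h_{\rm top}T}\big)+O\big(e^{(h_{\rm top}-\omega)T}\big)\qquad(T\to\infty).
\]
\end{enumerate}
\end{theorem}

\section{Preliminary Lemmas and Propositions}\label{sec3}

The letter $C$ denotes constants that depend only on $M$ and on the coding fixed below. They may change from line to line, and further dependence is shown by subscripts.

\subsection{Coding of geodesics}
Let $(\Sigma,\sigma)$ be a two-sided subshift of finite type. For $x\in\Sigma$ put $x^+=(x_n)_{n\ge0}\in\Sigma^+$ and $x^-=(x_n)_{n\le0}\in\Sigma^-$. Given elements $\gamma(i,j)\in\Gamma$ attached to the allowed transitions, define
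\[
\gamma_0(x)=\mathrm{id},\qquad\gamma_{n+1}(x)=\gamma_n(x)\gamma(x_n,x_{n+1}),\qquad o_n=o_n(x)=\gamma_n(x)o\qquad(n\in\Z).
\]

\begin{proposition}[\cite{Ra,Bo}; see also \cite{Se,AF}]\label{prop:code}
One can choose $\Sigma$ topologically mixing, and the $\gamma(i,j)$, so that the following hold.
\begin{enumerate}
\item[(S1)] The sequences $(o_n(x))_{n\in\Z}$ are quasi-geodesics with uniform constants. We denote their limits at $-\infty$ and $+\infty$ by $\xi(x)=\xi(x^-)$ and $\eta(x)=\eta(x^+)$.
\item[(S2)] For all $\xi\ne\eta$, the set of $x$ with $(\xi(x),\eta(x))\in\Gamma(\xi,\eta)$ is a nonempty finite union of $\sigma$-orbits.
\item[(S3)] Send a point $x$ of least period $n$ to the conjugacy class of $\gamma_n(x)$. After finitely many elements are removed on each side, this is a bijection from periodic $\sigma$-orbits to primitive conjugacy classes of $\Gamma$.
\end{enumerate}
\end{proposition}

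This statement is invariant under equivariant quasi-isometries, so it concerns a hyperbolic metric on $M$, for which it restates the coding by a Markov family of small rectangles. Lift each rectangle $R_i$ to the universal cover. An orbit leaving the lift of $R_i$ next meets the translate by $\gamma(i,j)$ of the lift of $R_j$. The coding is onto and finite-to-one, and it is one-to-one over orbits that avoid the sides of the rectangles. These sides lie in finitely many weak stable and unstable leaves, each containing at most one closed orbit. A transitive subshift is made mixing by inducing on a cyclic class.

By the Morse lemma and the thinness of quadrilaterals \cite{BH}, there is $D_0\geq1$ with the following properties. A geodesic joining two points of $\{\xi(x),\eta(x)\}\cup\{o_n\}$ is within Hausdorff distance $D_0$ of the corresponding part of the sequence. A segment from $B(o_m,D)$ to $B(o_n,D)$ passes within $D+D_0$ of $o_j$ for $m\le j\le n$, and within $D_0$ of $o_j$ for $m+C_D\le j\le n-C_D$. In particular the maps $\xi$ and $\eta$ are continuous. They have countable fibers in $\Sigma^-$ and $\Sigma^+$, as one sees by fixing the other half of the sequence in (S2).

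For $n\ge0$ put $t_n=t_n(x)=d(o,o_n)$. Then
\begin{equation}\label{eq:tn}
C^{-1}(n-j)-C\le t_n-t_j\le C(n-j)\qquad(0\le j\le n).
\end{equation}
If $c(0)\in B(o,D)$, and $c$ either tends to $\eta(x)$ or later meets $B(o_n,D)$, then $c(t_j)\in B(o_j,C_D)$ for $0\le j\le n$. We use these facts without comment.

\subsection{A word that forces hyperbolicity}
Given a word $w_*$, let $N(w)$ be the number of its occurrences in a word $w$. For $m\le n$ put $N_{m,n}=N_{n,m}=N(x_m\dots x_n)$.

\begin{lemma}\label{lem:marker}
There are an admissible word $w_*$ of length at least three and $\theta\in(0,1)$ with the following property. Let $x\in\Sigma$ and $m,n\in\Z$, and let $c:[s,t]\to\widetilde M$ be a geodesic from $B(o_m,D)$ to $B(o_n,D)$. Then every solution of $J''+KJ=0$ along $c$ with $J,J'\ge0$ satisfies
\[
J(s)\le C_D\,\theta^{N_{m,n}}J(t).
\]
Moreover, if $w_*$ occurs in $x$, only one geodesic joins $\xi(x)$ to $\eta(x)$.
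\end{lemma}

\begin{proof}
By the Gauss--Bonnet formula there are $p_0$ and $\epsilon_0>0$ with $K\le-\epsilon_0^2$ on $B(p_0,2\epsilon_0)$. Take a geodesic $c^*$ through $p_0$. By (S2), after a translation it joins $\xi(x^*)$ to $\eta(x^*)$ for some $x^*\in\Sigma$. It bounds no flat strip, so it is the only geodesic with these endpoints.

For large $k$, every segment from $B(o_{-k}(x^*),D_0)$ to $B(o_k(x^*),D_0)$ meets $B(p_0,\epsilon_0)$. Otherwise a sequence of such segments would converge to a second geodesic with the endpoints of $c^*$. Fix such a $k$, large enough that each of these segments contains a piece of length $\epsilon_0$ on which $K\le-\epsilon_0^2$. Put $w_*=x^*_{-k}\dots x^*_k$. The last assertion of the lemma follows.

Each occurrence of $w_*$ between $m$ and $n$, at distance at least $C_D$ from both, gives such a piece of $c$. There is $n_0$, independent of $D$, such that occurrences at least $n_0$ apart give disjoint pieces. So there are at least $N_{m,n}/n_0-C_D$ disjoint pieces. The function $J$ is nondecreasing and gains a factor $\cosh(\epsilon_0^2)$ on each of them. Take $\theta=\cosh(\epsilon_0^2)^{-1/n_0}$.
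\end{proof}

\begin{lemma}\label{lem:fan}
Let $x\in\Sigma$ and let $c,\tilde c$ be geodesics.
\begin{enumerate}
\item Suppose $c(0)=\tilde c(0)$, $T\ge D+1$ and $d(c(T),\tilde c(T))\le D$. Then the geodesics $c_\varphi$ issued from $c(0)$ between $c$ and $\tilde c$ satisfy $d(c_\varphi(T),c(T))\le2D$ and $\int J_\varphi(T)\,d\varphi\le C_D$.
\item Suppose $c(0)=\tilde c(0)$, $0\le t\le T$, $c(t)\in B(o_m,D)$ and $c(T),\tilde c(T)\in B(o_n,D)$. Then $d(c(t),\tilde c(t))\le C_D\theta^{N_{m,n}}$.
\item Suppose that both geodesics meet $B(o_m,D)$ and later $B(o_n,D)$. After a translation of the parameter of $\tilde c$,
\[
d(c(t),\tilde c(t))\le C_D\big(\theta^{N_{m,j}}+\theta^{N_{j,n}}\big)\quad\text{whenever }m\le j\le n\text{ and }c(t)\in B(o_j,D).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The geodesic $c_\varphi$ meets the segment $[c(T),\tilde c(T)]$ at a time $T_\varphi\in[T-D,T]$. This gives the first claim. The length of the segment is at least $\int J_\varphi(T_\varphi)\,d\varphi$, and $J_\varphi(T)\le e^{2D}J_\varphi(T_\varphi)$ by \eqref{eq:ubound}.

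(2) If $T<2D+1$, then $|n-m|\le C_D$ and the claim is trivial. Otherwise (1) and convexity give $c_\varphi(t)\in B(o_m,5D)$ and $c_\varphi(T)\in B(o_n,5D)$. By Lemma \ref{lem:marker} and (1),
\[
d(c(t),\tilde c(t))\le\int J_\varphi(t)\,d\varphi\le C_D\theta^{N_{m,n}}\int J_\varphi(T)\,d\varphi\le C_D\theta^{N_{m,n}}.
\]

(3) Join the point of $c$ near $o_m$ to the point of $\tilde c$ near $o_n$ by a geodesic $c'$. Apply (2) to $c,c'$, and then to $c',\tilde c$ with time reversed. The indices $j$ within $C_D$ of $m$ or $n$ are trivial.
\end{proof}

\subsection{Regularity of the roof function}
For distinct $x,y\in\Sigma^+$ with $x_0=y_0$, put $d_*(x,y)=\theta^{N(w)}$, where $w$ is their longest common prefix. Put $d_*(x,x)=0$. The roof function and its Birkhoff sums are
\[
r(x)=\beta_{\eta(x)}(o,o_1(x)),\qquad r_n(x)=\beta_{\eta(x)}(o,o_n(x)).
\]
The function $r$ is continuous on $\Sigma^+$, and $|r_n-t_n|\le2D_0$ for $n\ge0$. For $x\in\Sigma$ put $G(x)=G_o(\xi(x),\eta(x))\in[0,2D_0]$. Let $\Sigma'$ be the set of $x\in\Sigma$ that contain $w_*$. For $x\in\Sigma'$, let $c_x$ be the geodesic from $\xi(x)$ to $\eta(x)$ with $\beta_{\eta(x)}(o,c_x(t))=t$, and put $v(x)=\dot c_x(0)$. Then $c_x(0)\in B(o,2D_0)$.

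\begin{lemma}\label{lem:reg}
\begin{enumerate}
\item If $x,y\in\Sigma^+$ agree up to index $n$, then
\[
|r_n(x)-r_n(y)|\le Cd_*(\sigma^nx,\sigma^ny).
\]
\item If $x,y\in\Sigma$ and $x^-=y^-$, then $|G(x)-G(y)|\le Cd_*(x^+,y^+)$.
\item If $x,y\in\Sigma'$ agree on $[-j,j]$, then $d(v(x),v(y))\le C(\theta^{N_{-j,0}}+\theta^{N_{0,j}})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x,y\in\Sigma^+$ with $x_0=y_0$. Lemma \ref{lem:fan}(2) with $t=1$ and $m=0$ shows that $\eta(x)$ and $\eta(y)$ are seen from any point of $B(o,D)$ under an angle at most $C_Dd_*(x,y)$. Integrating the gradients gives
\begin{equation}\label{eq:bus}
|\beta_{\eta(x)}(o,p)-\beta_{\eta(y)}(o,p)|\le C_Dd_*(x,y)\qquad(p\in B(o,D)).
\end{equation}
This proves (2), since the maximum in \eqref{eq:G} is attained in $B(o,D_0)$.

For (1), put $q=\gamma_n(x)^{-1}o$, $\eta=\eta(\sigma^nx)$ and $\eta'=\eta(\sigma^ny)$. The ray from $q$ to $\eta$ contains a point $p\in B(o,D_0)$, and $\beta_\eta(q,p)=d(q,p)\ge\beta_{\eta'}(q,p)$. Therefore
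\[
r_n(x)-r_n(y)=\beta_\eta(q,o)-\beta_{\eta'}(q,o)\ge\beta_\eta(p,o)-\beta_{\eta'}(p,o)\ge-Cd_*(\sigma^nx,\sigma^ny).
\]
Now exchange $x$ and $y$.

For (3), put $\Delta=\theta^{N_{-j,0}}+\theta^{N_{0,j}}$. Lemma \ref{lem:fan}(3) gives $t'$ with $d(c_x(t),c_y(t+t'))\le C\Delta$ for $0\le t\le1$. By \eqref{eq:bus},
\[
t'=\beta_{\eta(y)}(o,c_y(t'))=\beta_{\eta(x)}(o,c_x(0))+O(\Delta)=O(\Delta).
\]
So $c_x$ and $c_y$ are $C\Delta$-close on $[0,1]$.
\end{proof}

\subsection{Two distortion lemmas}\label{ss:dist}
Fix $c_0>0$; its value is chosen in Subsection \ref{ss:osc}. Call an interval of indices $[j,k]$ \emph{poor} for $x$ if $N_{j,k}<c_0(k-j+1)$. Let $\epsilon>0$ and $l\ge1$. We call $x\in\Sigma^+$ \emph{$n$-typical} if every family of disjoint poor subintervals of $[0,n]$, each of length at least $l$, has total length less than $\epsilon n$. In the manner of Pliss and Alves, we call $k$ a \emph{hyperbolic time} if no interval $[j,k]$ with $j\ge0$ and length at least $l$ is poor.

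Let $x$ be $n$-typical and $\epsilon n\ge l$. Then no subinterval of $[0,n]$ of length at least $\epsilon n$ is poor. Also, fewer than $\epsilon n$ times in $[0,n]$ fail to be hyperbolic, because these times can be covered from right to left by disjoint poor intervals of length at least $l$.

Put $\ell_k(x)=\log J_{\tilde c}(t_k)$, where $\tilde c$ is the geodesic from $o$ to $o_k(x)$. This depends only on $x_0\dots x_k$.

\begin{lemma}\label{lem:dist1}
Let $n$ be large in terms of $\epsilon,l,D$, let $x$ be $n$-typical, and let $k\le n$ with $t_k\ge1$. If $c(0)\in B(o,D)$ and $c(t_k)\in B(o_k,D)$, then
\[
|\log J_c(t_k)-\ell_k(x)|\le C_D\,\epsilon n .
\]
\end{lemma}

\begin{proof}
Put $i=\lceil\epsilon n\rceil$. If $k\le3i$, both terms lie in $[0,C\epsilon n]$. Otherwise Lemma \ref{lem:fan}(3) gives $|t'|\le C_D$ with $d(c(t),\tilde c(t+t'))\le C_D\theta^{c_0\epsilon n}$ for $t_i\le t\le t_{k-i}$. Let $u=J_c'/J_c$ and $\tilde u=J_{\tilde c}'/J_{\tilde c}$. Lemma \ref{lem:marker} gives $J_c(t_i)\le C_D\theta^{c_0\epsilon n}J_c(t_{2i})$. So \eqref{eq:ric} with $s=t_i$ yields
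\[
|u(t)-\tilde u(t+t')|\le C_Dn\theta^{c_0\epsilon n}\qquad(t_{2i}\le t\le t_{k-i}).
\]
The integral of this over the indicated interval is at most $1$ for large $n$. The rest of $[1,t_k]$ has length at most $C\epsilon n$, and there we use \eqref{eq:ubound}.
\end{proof}

\begin{lemma}\label{lem:dist2}
For $D\ge1$ there is $C'=C_{D,l}$ with the following property. Let $k$ be a hyperbolic time of $x$ with $T=t_k\ge D+1$. Let $c$ start in $B(o,D_0)$ and tend to $\eta(x)$, and let $\tilde c$ start at $c(0)$ at an angle $\varphi$ to $c$.
\begin{enumerate}
\item If $d(c(T),\tilde c(T))\le D$, then $\varphi J_c(T)\le C'$.
\item If $C'\varphi J_c(T)\le1$, then $d(c(T),\tilde c(T))\le C'\varphi J_c(T)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose $d(c(T),\tilde c(T))\le2D$. By Lemma \ref{lem:fan}(2), \eqref{eq:tn} and the hyperbolicity of $k$, we have $d(c(t),\tilde c(t))\le C_{D,l}e^{-(T-t)/C}$ on $[0,T]$. By \eqref{eq:ric} with $s=0$, a bound of the same form holds for $|J_c'/J_c-J_{\tilde c}'/J_{\tilde c}|$. Hence $|\log(J_{\tilde c}(T)/J_c(T))|\le C_{D,l}$. Now (1) follows from Lemma \ref{lem:fan}(1). For (2), rotate $c$ towards $\tilde c$. As long as the point at time $T$ stays within $2D$ of $c(T)$, it moves with speed at most $C'J_c(T)$. So it never gets farther than $C'\varphi J_c(T)\le1$ from $c(T)$.
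\end{proof}

\subsection{An oscillatory integral on the line}
Fix integers $A\ge2$ and $m\ge1$. We call $X\in\R$ \emph{spread} for a probability measure $\PP$ on $\R$ if
\begin{equation}\label{eq:spread}
\PP\big(B(X,A^{-j-1/9})\big)\le\tfrac12\,\PP\big(B(X,A^{-j-1/100})\big)
\end{equation}
for at least $5m/6$ of the indices $j\in\{0,\dots,m-1\}$.

\begin{proposition}\label{prop:osc}
There is an absolute constant $A_0$ such that the following holds for $A\ge A_0$ and $m\ge1$. For $i=1,2$, let $\PP_i$ be a probability measure on an interval of length $1/2$. Let $|f_i|\le1$, with $f_i=0$ almost everywhere outside the points spread for $\PP_i$. Then
\[
\left|\iint e^{\pm iA^{m-1}XY}f_1(X)f_2(Y)\,d\PP_1(X)\,d\PP_2(Y)\right|\le7e^{-m/A}.
\]
\end{proposition}

\begin{proof}
By conjugation we may take the sign $+$. Translating the measures multiplies the kernel by unimodular functions of one variable, so we are free to translate them. Write points of $[0,1)$ as
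\[
X=\sum_{j\ge1}A^{1-j}X_j,\qquad X_j\in\{0,1/A,\dots,1-1/A\}.
\]
Put $s_j(X)=1$ if the conditional law of $X_j$ given $X_1,\dots,X_{j-1}$ under $\PP_1$ has variance at least $A^{-1/3}$, and $s_j(X)=0$ otherwise. Put $S=s_1+\dots+s_m$. Define $s_j'$ and $S'$ from $\PP_2$ in the same way.

\emph{Step 1: most digits have large variance.} Call $X_j$ \emph{extreme} if it lies outside $[A^{-1/100},1-2A^{-1/100}]$. The Lebesgue measure of the points with at least $m/12$ extreme digits among the first $m$ is at most $2^m(5A^{-1/100})^{m/12}\le e^{-m}$. Move $\PP_1$ into $[0,1/2]$ and average over the translations by $[0,1/2)$. For some translation, which we fix, these points have $\PP_1$-measure at most $2e^{-m}$.

Call $X_j$ \emph{rare} if $s_j(X)=0$ and $X_j$ is farther than $A^{-1/8}$ from its conditional mean. By Chebyshev's inequality this has conditional probability at most $A^{-1/12}$, given the earlier digits. So the points with at least $m/12$ rare digits among the first $m$ have measure at most $2^mA^{-m/144}\le e^{-m}$.

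Suppose that $s_{j+1}(X)=0$ and that $X_{j+1}$ is neither extreme nor rare. Let $I$ be the interval of points with the same first $j$ digits as $X$; we may assume $\PP_1(I)>0$. The larger ball in \eqref{eq:spread} lies in $I$. The smaller one contains every point of $I$ whose next digit is not rare, since $2A^{-1/8}+A^{-1}\le A^{-1/9}$. It therefore has measure greater than $\PP_1(I)/2$, and \eqref{eq:spread} fails for this $j$. Consequently, outside a set of measure $3e^{-m}$, every spread point has $S\ge2m/3$. The same applies to $\PP_2$. At the cost of an error $6e^{-m}$, we may assume that $f_1$ and $f_2$ vanish outside $\{S\ge2m/3\}$ and $\{S'\ge2m/3\}$.

\emph{Step 2: one digit.} For two probability measures on $[0,1]$, let $\mathcal K$ be the operator between their $L^2$ spaces with kernel $e^{iab}$. Let $a,a'$ and $b,b'$ be independent samples of the two measures. Since $\cos z\le1-z^2/4$ for $|z|\le1$,
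\[
\|\mathcal K\|^4\le\operatorname{tr}\big((\mathcal K\mathcal K^*)^2\big)=\mathbb E\cos\big((a-a')(b-b')\big)\le1-\Var(a)\Var(b).
\]
So $\|\mathcal K\|\le1$ always. If both variances are at least $A^{-1/3}$, then $\|\mathcal K\|\le e^{-\tau}$, where $\tau=A^{-2/3}/4$.

\emph{Step 3: all digits.} Split the phase as
\[
A^{m-1}XY=\sum_{j,k\ge1}A^{m+1-j-k}X_jY_k=\phi_0+\phi_1,
\]
where $\phi_0$ collects the terms with $j+k\le m+1$. We claim that the kernel
\begin{equation}\label{eq:kernel}
\exp\big(i\phi_0(X,Y)+\tau(S(X)+S'(Y)-m)\big)
\end{equation}
has norm at most $1$ from $L^2(\PP_2)$ to $L^2(\PP_1)$. Given $f\in L^2(\PP_2)$, put $F_0=\mathbb E(f\mid Y_1,\dots,Y_m)$. For $1\le j\le m$ and $k=m+1-j$, define a function of $X_1,\dots,X_j$ and $Y_1,\dots,Y_{k-1}$ by
\[
F_j=e^{\tau(s_j+s'_k-1)}\sum_{Y_k}\PP_2(Y_k\mid Y_1,\dots,Y_{k-1})\exp\Big(iY_k\sum_{j'\le j}A^{j-j'}X_{j'}\Big)F_{j-1}.
\]
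Freeze $X_1,\dots,X_{j-1}$ and $Y_1,\dots,Y_{k-1}$. This fixes $s_j$ and $s_k'$. The terms with $j'<j$ multiply $F_{j-1}$ by a unimodular function of $Y_k$, and what remains of the sum is an operator as in Step 2. Since $s_j+s_k'-1\le s_js_k'$, we get $\|F_j\|\le\|F_{j-1}\|$ in $L^2(\PP_1\times\PP_2)$. As $F_m$ is the image of $f$ under \eqref{eq:kernel}, the claim follows. Hence
\[
\left|\iint e^{i\phi_0}\tilde f_1(X)\tilde f_2(Y)\,d\PP_1\,d\PP_2\right|\le e^{\tau m-4\tau m/3}=e^{-\tau m/3}\qquad\text{whenever }|\tilde f_i|\le|f_i|.
\]
Finally, the coefficients of $\phi_1$ add up to $\sum_{j\ge1}(m+j)A^{-j}\le3m/A$. The exponential series writes $e^{i\phi_1}$ as a sum of products $a(X)b(Y)$ with $\sum\|a\|_\infty\|b\|_\infty\le e^{3m/A}$. The integral with the full phase is therefore at most $e^{3m/A-\tau m/3}$, which is at most $e^{-m/A}$ for large $A$.
\end{proof}

\section{Proof of Main Result}\label{sec4}

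By \eqref{eq:tn}, the pressure of $-hr$ on $\Sigma^+$ vanishes for a unique $h>0$. For $s\in\mathbb C$ define the transfer operators
\[
\cL_sf(x)=\sum_{\sigma y=x}e^{-(h+s)r(y)}f(y),\qquad\cL=\cL_0 .
\]
Subsections \ref{ss:cone} and \ref{ss:contr} treat $\cL$ by the cone method, and Subsection \ref{ss:mme} identifies the resulting measure with $\mm$. Subsections \ref{ss:osc} and \ref{ss:twist} treat $\cL_s$. The two parts of Theorem \ref{main} are deduced in Subsections \ref{ss:corr} and \ref{ss:count}.

\subsection{Construction of the Birkhoff cone}\label{ss:cone}
By the Schauder--Tychonoff theorem, $\cL^*\nu=\lambda\nu$ for a probability measure $\nu$ on $\Sigma^+$ and some $\lambda>0$. Topological mixing gives $\nu[i]>0$ for every symbol $i$. Integrating $\cL^n1_{[x_0\dots x_n]}$ and using Lemma \ref{lem:reg}(1), we find $\nu[x_0\dots x_n]\asymp\lambda^{-n}e^{-hr_n(x)}$. Summing over words shows that $\lambda=1$. Thus
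\begin{equation}\label{eq:gibbs}
\nu[x_0\dots x_n]\asymp e^{-hr_n(x)},\qquad\nu[x_0\dots x_{n+k}]\asymp\nu[x_0\dots x_n]\,\nu[x_n\dots x_{n+k}].
\end{equation}
In particular $\nu$ has no atoms. By topological mixing and \eqref{eq:gibbs}, there is $n_1$ such that, given any prefix, $w_*$ occurs in the next $n_1$ symbols with conditional probability at least $1/C$. Hence there is $\rho\in(0,1)$ with
\begin{equation}\label{eq:rho}
\int\theta^{N_{0,n}}\,d\nu\le C\rho^n\qquad(n\ge0).
\end{equation}

Let $\cB$ be the Banach algebra of bounded Borel functions on $\Sigma^+$ for which
\[
|f|_*=\sup_{x_0=y_0,\ x\ne y}\frac{|f(x)-f(y)|}{d_*(x,y)}<\infty .
\]
Put $\|f\|=\|f\|_\infty+|f|_*$ and $\|f\|_{(s)}=\|f\|_\infty+|f|_*/(1+|s|)$, and write $\|f\|_1$ for the norm in $L^1(\nu)$. Lemma \ref{lem:reg}(1) shows that $r\in\cB$.

\begin{lemma}\label{lem:LY}
For $|\re s|\le1$, $n\ge0$ and $f\in\cB$,
\[
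\|\cL_s^nf\|_{(s)}\le Ce^{Cn|\re s|}\big(\|f\|_1+\rho^n|f|_*\big).
\]
\end{lemma}

\begin{proof}
For a word $w=w_0\dots w_n$ and a point $x$ with $x_0=w_n$, let $wx$ be the preimage of $x$ under $\sigma^n$ in $[w]$. By \eqref{eq:gibbs}, its weight $e^{-(h+s)r_n(wx)}$ has modulus at most $Ce^{Cn|\re s|}\nu[w]$. By Lemma \ref{lem:reg}(1), the weight changes by at most $C(1+|s|)d_*(x,y)$ times this bound when $x$ is replaced by $y$. Moreover
\[
|f(wx)|\le\frac1{\nu[w]}\int_{[w]}|f|\,d\nu+\theta^{N(w)}|f|_*,\qquad|f(wx)-f(wy)|\le\theta^{N(w)}|f|_*\,d_*(x,y).
\]
Sum over $w$ and use \eqref{eq:rho}.
\end{proof}

In particular $s\mapsto\cL_s=\cL(e^{-sr}\,\cdot)$ is an entire family of operators on $\cB$. Let $R$ be four times the constant $C$ of Lemma \ref{lem:LY}, and define the convex cone
\[
\cC=\Big\{f\in\cB:\ f\ge0,\ \int f\,d\nu>0,\ |f|_*\le R\int f\,d\nu\Big\}.
\]
A function on $\Sigma^+$ assigns a number to each local stable leaf. Positivity and the bound on $|f|_*$ are thus the counterparts of the conditions (C1) and (C3) of \cite{Liu}. The set $\cC\cup\{0\}$ is closed, and $\|f\|\le C\int f\,d\nu$ on it, because $d_*\le1$ and $\nu[i]>0$ for all $i$.

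\subsection{Contraction of the transfer operator}\label{ss:contr}

\begin{lemma}\label{lem:diam}
There is $n_2$ such that $\cL^{n_2}\cC$ is a subset of $\cC$ of finite projective diameter.
\end{lemma}

\begin{proof}
Let $f\in\cC$ with $\int f\,d\nu=1$, and let $g=\cL^{n+k}f$, where $k$ is such that any two symbols are joined by a path of $k$ transitions. Then $\int g\,d\nu=1$, and Lemma \ref{lem:LY} gives $\|g\|\le R/2$ for large $n$. Every point has a preimage under $\sigma^{n+k}$ in every cylinder $[w]=[w_0\dots w_n]$. So, for large $n$,
\[
\inf g\ge C^{-1}\sum_w\nu[w]\inf_{[w]}f\ge C^{-1}(1-CR\rho^n)\ge(2C)^{-1}.
\]
Fix such an $n$. Then $g-t\in\cC$ for $t=\min\{1/2,(2C)^{-1}\}$, and $t'-g\in\cC$ for $t'=R+2$. Hence $g$ is within projective distance $\log(t'/t)$ of the constant function $1$.
\end{proof}

\begin{proposition}\label{prop:gap}
There are $\psi\in\cC$ with $\inf\psi>0$, $\int\psi\,d\nu=1$ and $\cL\psi=\psi$, and a number $\varrho<1$, such that
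\[
\Big\|\cL^nf-\psi\int f\,d\nu\Big\|\le C\varrho^n\|f\|\qquad(f\in\cB,\ n\ge0).
\]
\end{proposition}

\begin{proof}
Let $f,g\in\cC$ have integral $1$ and projective distance $\Theta$. Then $f-tg\in\cC\cup\{0\}$ for some $t\in[e^{-\Theta},1]$, so $\|f-g\|\le\|f-tg\|+(1-t)\|g\|\le C\Theta$. By Lemma \ref{lem:diam} and Birkhoff's inequality (Proposition \ref{prop:birk}), the sequences $\cL^{kn_2}f$, for all such $f$, converge uniformly and exponentially fast to one limit $\psi$. The proof of Lemma \ref{lem:diam} gives $\inf\psi>0$. Since $f+C\|f\|\in\cC$ for every nonzero real $f\in\cB$, the estimate holds when $n$ is a multiple of $n_2$. Then $\cL\psi=\lim_k\cL^{kn_2}\cL1=\psi$, and the estimate follows for all $n$.
\end{proof}

\subsection{Construction of the measure of maximal entropy}\label{ss:mme}
The measure $\psi\nu$ is $\sigma$-invariant and mixing. Let $\mu$ be its invariant extension to $\Sigma$, with marginals $\mu^\pm$ on $\Sigma^\pm$. It satisfies \eqref{eq:gibbs} and \eqref{eq:rho}, and $\mu(\Sigma')=1$. By \eqref{eq:gibbs},
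\begin{equation}\label{eq:qb}
\mu(E\cap E')\le C\mu(E)\mu(E')
\end{equation}
whenever $E$ depends on the coordinates $\le k$ and $E'$ on the coordinates $\ge k$.

Let $\varpi(x,t)\in SM$ be the projection of $g_tv(x)$, for $x\in\Sigma'$ and $t\in\R$. Then $\varpi(\sigma x,t-r(x))=\varpi(x,t)$. The quotient of $\Sigma\times\R$ by this identification is an ordinary suspension, since $r$ is cohomologous to $r_n/n$, which is positive for large $n$. It carries the flow-invariant probability measure induced by $(\mu\times dt)/\bar r$, where $\bar r=\int r\,d\mu>0$.

\begin{lemma}\label{lem:mme}
We have $h=h_{\rm top}$, and $\varpi$ sends this measure to $\mm$.
\end{lemma}

\begin{proof}
By \eqref{eq:gibbs}, $\mu$ has entropy $h\bar r$. By Abramov's formula the suspension has entropy $h$. The map $\varpi$ is countable-to-one by (S2), so the image measure also has entropy $h$. Thus $h\le h_{\rm top}$.

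Conversely, apply (S2) to the geodesic through $o$ and $\gamma o$. It shows that all but finitely many $\gamma\in\Gamma$ have the form $\gamma'\gamma_n(x)\gamma''$, with $n\geq0$ and $\gamma',\gamma''$ in a fixed finite set. By \eqref{eq:gibbs} and \eqref{eq:tn}, the series $\sum_\gamma e^{-h'd(o,\gamma o)}$ converges for all $h'>h$. Manning's theorem gives $h_{\rm top}\le h$, and Knieper's theorem identifies the measure.
\end{proof}

\subsection{Oscillation of the Gromov product}\label{ss:osc}
Define $c_0$ by $\theta^{c_0}=\rho^{1/2}$. The two lemmas below are stated for $\Sigma^+$. Their proofs, and those of Subsection \ref{ss:dist}, apply equally to $\Sigma^-$, $\mu^-$ and $\xi$, with the indices reversed.

\begin{lemma}\label{lem:typ}
For every $\epsilon>0$ there is $l$ such that, for all $n\geq1$, the set of sequences that are not $n$-typical has measure at most $\rho^{\epsilon n/8}$.
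\end{lemma}

\begin{proof}
By \eqref{eq:rho} and Markov's inequality, an interval of length $k$ is poor with probability at most $C\rho^{k/2}$. By \eqref{eq:qb}, given disjoint intervals of lengths $k_i$ are all poor with probability at most $\prod_iC\rho^{k_i/2}$. If $\sum k_i\ge\epsilon n$, this is at most $\rho^{\epsilon n/4}\prod_iC\rho^{k_i/4}$. Summing over the right endpoints and the lengths gives at most $\rho^{\epsilon n/4}(1+C\sum_{k\ge l}\rho^{k/4})^{n+1}$. Take $l$ large.
\end{proof}

\begin{lemma}\label{lem:spread}
For every $l$ there is $\Lambda>1$ with the following property. Let $i$ be a hyperbolic time of $x\in\Sigma^+$ with $t_i\ge\Lambda$, let $p\in B(o,D_0)$, and let $J=J_c(t_i)$, where $c$ is the ray from $p$ to $\eta(x)$. Let $k\le i$, and put
\[
Z(a)=\{y\in[x_0\dots x_k]:\angle_p(\eta(y),\eta(x))\le a\}.
\]
Then $\mu^+\big(Z(1/(\Lambda J))\big)\le\frac12\mu^+\big(Z(\Lambda/J)\big)$.
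\end{lemma}

\begin{proof}
Put $T=t_i(x)$. Partition $[x_0\dots x_k]$ into cylinders $Z'=[y_0\dots y_j]$, where $j$ is the first index $\ge k$ with $t_j(y)\ge T$. By \eqref{eq:tn}, $t_j(y)\le T+C$. So for every $z\in Z'$, the ray $c^z$ from $p$ to $\eta(z)$ has $c^z(T)\in B(o_j(y),C)$.

Suppose that $Z'$ meets $Z(1/(\Lambda J))$, with $\Lambda$ large. For $z$ in the intersection, Lemma \ref{lem:dist2}(2) gives $d(c^z(T),c(T))\le C_l/\Lambda\le1$. Hence $d(c^z(T),c(T))\le C$ for all $z\in Z'$, and Lemma \ref{lem:dist2}(1) gives $Z'\subset Z(\Lambda/J)$.

It remains to show that the intersection has at most half of the measure of $Z'$. For $z$ in it, convexity shows that $c^z$ and $c$ are $(C_l/\Lambda)$-close on $[T-1,T]$. So the vectors $\gamma_j(y)^{-1}\dot c^z(T)$ form a set of diameter at most $C_l/\Lambda$ in a fixed compact subset of $S\widetilde M$. Their forward endpoints are the points $\eta(\sigma^jz)$. By uniform continuity, these lie in a subset of $\partial\widetilde M$ whose diameter tends to $0$ uniformly as $\Lambda\to\infty$. The measure $\eta_*\mu^+$ has no atoms, since $\eta$ has countable fibers. Sets of small diameter therefore have uniformly small measure, and \eqref{eq:qb} completes the proof.
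\end{proof}

\begin{proposition}\label{prop:gromov}
There is $\alpha\in(0,1)$ such that, if $|\re s|\le1$ and $b=\im s$ has large modulus, then for all Borel functions $F^\pm$ on $\Sigma^\pm$ with $|F^\pm|\le1$,
\[
\left|\iint_{x_0^-=x_0^+}e^{(h+s)G_o(\xi(x^-),\eta(x^+))}F^-(x^-)F^+(x^+)\,d\mu^-\,d\mu^+\right|\le|b|^{-\alpha}.
\]
\end{proposition}

\begin{proof}
Choose $C_1,C_2\ge1$ with $\theta^{c_0C_1}\le e^{-4}$ and $t_i\le C_2i$ for all $i$. Define $\delta$, $L$ and $n$ by
\[
\delta=\min\Big\{\frac1{10},\frac{c_0\log(1/\theta)}{5C_2}\Big\},\qquad|b|=e^{(2+\delta)L},\qquad n=\lceil C_1L\rceil .
\]
We choose, in this order, a small $\epsilon$, the numbers $l$ and $\Lambda$ of Lemmas \ref{lem:typ} and \ref{lem:spread}, and an integer $A\ge\max\{A_0,\Lambda^{100}\}$ that is also large in terms of the surface. Finally $|b|$ is large. The constants in $O(\epsilon n)$ below do not depend on $\epsilon$, $l$ or $A$. By Lemma \ref{lem:typ}, at the cost of an error $C\rho^{\epsilon n/8}$, we may assume that $F^\pm$ vanish outside the $n$-typical sequences. We call these simply typical.

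\emph{Step 1: small boxes.} For $x\in\Sigma^+$, let $k=k(x)$ be the first index with $\ell_k(x)\ge L$. Then $k\ge L/C_2$. Suppose that $x$ is typical. Lemma \ref{lem:marker} gives
\begin{equation}\label{eq:3L}
\log J_c(t_n)\ge3L
\end{equation}
for every geodesic $c$ from $B(o,D_0)$ to $o_n$ or to $\eta(x)$. In particular $k\le n$. Lemma \ref{lem:dist1}, applied with $k$ and with $k-1$, and \eqref{eq:ubound} give
\begin{equation}\label{eq:L}
\log J_c(t_k)=L+O(\epsilon n)
\end{equation}
whenever $c(0)\in B(o,D_0)$ and $c(t_k)$ is at bounded distance from $o_k$. By Lemma \ref{lem:fan}(1), the set $\eta([x_0\dots x_k])$ is then seen from every point of $B(o,D_0)$ under an angle at most
\[
a_1=e^{-L+C\epsilon n}.
\]
The cylinders $[x_0\dots x_{k(x)}]$ with $x$ typical are equal or disjoint. Construct such cylinders in $\Sigma^-$ as well. It suffices to prove a bound by a negative power of $|b|$ for the average of the integrand over each product $Z^-\times Z^+$ of two such cylinders with the same symbol at $0$.

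\emph{Step 2: the phase is bilinear on a box.} Pick typical points of $Z^-$ and $Z^+$, with endpoints $\xi_0$ and $\eta_0$. Let $p\in B(o,D_0)$ lie on a geodesic from $\xi_0$ to $\eta_0$, and let $q(z)$, $z\in\R$, be the orthogonal geodesic with $q(0)=p$. For $\xi\in\xi(Z^-)$ and $\eta\in\eta(Z^+)$, let $\varphi_-$ and $\varphi_+$ be the angles at $p$ from $\xi_0$ to $\xi$ and from $\eta_0$ to $\eta$, counted positively towards $\dot q(0)$. Then $|\varphi_\pm|\le a_1$. Put
\[
Q=U(p,\xi_0)+U(p,\eta_0),\qquad a_2=8a_1/Q .
\]
Let $c$ be the ray from $p$ to $\eta_0$. The function $J(t)=\exp(-\int_0^tU(c(\tau),\eta_0)\,d\tau)$ solves the Jacobi equation, so it is convex. Lemma \ref{lem:marker}, with time reversed, gives $J(t_n)\le1/2$. Hence $U(p,\eta_0)=-J'(0)\ge1/(2t_n)$, and $1/(Cn)\le Q\le2$.

For $|z|\le a_2$, the ray from $q(z)$ to $\eta$ is within $a_2+a_1e^t$ of $c$ at time $t$. Put $i=\lfloor L/(2C_2)\rfloor$. Then $t_i\le L/2$, and $[0,i]$ is not poor if $\epsilon$ is small. Apply \eqref{eq:ric} backwards from time $t_i$, and bound its first term by Lemma \ref{lem:marker}. For small $\epsilon$ we get
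\[
|U(q(z),\eta)-U(p,\eta_0)|\le C\theta^{c_0i}+C(a_2L+a_1e^{L/2})\le e^{-2\delta L}.
\]
The function $f(z)=\beta_\eta(p,q(z))$ satisfies $f(0)=0$, $f'(0)=\sin\varphi_+$ and $f''=-U(q(z),\eta)(1-f'^2)$. In particular $|f'|\le2a_2$ for $|z|\le a_2$. The same arguments apply to $\xi$. So for $|z|\le a_2$,
\[
\beta_\xi(p,q(z))+\beta_\eta(p,q(z))=(\varphi_-+\varphi_+)z-\tfrac12Qz^2+O(e^{-2\delta L}a_2^2).
\]
The left side is concave on $\R$ and vanishes at $0$. At $z=\pm a_2$ it is at most $-Qa_2^2/4+O(e^{-2\delta L}a_2^2)<0$. Its maximum is therefore attained in $[-a_2,a_2]$. This maximum equals $G_p(\xi,\eta)$, because a geodesic from $\xi$ to $\eta$ crosses $q(\R)$. We conclude that
\[
G_p(\xi,\eta)=\frac{(\varphi_-+\varphi_+)^2}{2Q}+O(e^{-2\delta L}a_2^2).
\]
For small $\epsilon$, both $|b|e^{-2\delta L}a_2^2$ and $a_1^2/Q$ are at most $e^{-\delta L/2}$. By \eqref{eq:Gbase}, there are functions $H^\pm$, bounded by $C$, such that on the box
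\begin{equation}\label{eq:bil}
e^{(h+s)G_o(\xi,\eta)}=H^-(\xi)H^+(\eta)\,e^{ib\varphi_-\varphi_+/Q}+O(e^{-\delta L/2}).
\end{equation}
Choose an integer $m$ and a number $a\in[4a_1,4a_1A^{1/2})$ with $|b|a^2/Q=A^{m-1}$. Then
\begin{equation}\label{eq:m}
\log(1/a)=L+O(\epsilon n),\qquad m\log A=\delta L+O(\epsilon n).
\end{equation}
Let $\PP_1$ and $\PP_2$ be the laws of $X=\varphi_-/a$ and $Y=\varphi_+/a$ under the normalized restrictions of $\mu^-$ to $Z^-$ and of $\mu^+$ to $Z^+$. They are supported in $[-1/4,1/4]$, and the phase in \eqref{eq:bil} is $\pm A^{m-1}XY$.

\emph{Step 3: typical sequences give spread points.} Let $x\in Z^+=[x_0\dots x_k]$ be typical. Let $c$ now be the ray from $p$ to $\eta(x)$, and put $\ell_i'=\log J_c(t_i)$ for $k\le i\le n$. By \eqref{eq:ubound}, $|\ell'_{i+1}-\ell'_i|\le C$. Consider the disjoint intervals
\[
I_j=\big[\log(A^{j+1/50}/a),\ \log(A^{j+1/25}/a)\big]\qquad(0\le j<m).
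\]
By \eqref{eq:3L}, \eqref{eq:L} and \eqref{eq:m}, all but $O(\epsilon n)/\log A$ of them lie in $[\ell_k',\ell_n']$. Each of those contains $\ell_i'$ for at least $C^{-1}\log A$ indices $i$. Fewer than $\epsilon n$ indices fail to be hyperbolic. So, for all but $O(\epsilon n)/\log A$ values of $j$, there is a hyperbolic time $i\ge k$ with $\ell_i'\in I_j$. By \eqref{eq:m}, the number of exceptions is at most $m/6$ if $\epsilon$ is small.

For such $j$ and $i$, the number $J=e^{\ell_i'}$ satisfies
\[
aA^{-j-1/9}\le\frac{A^{1/25-1/9}}J\le\frac1{\Lambda J},\qquad aA^{-j-1/100}\ge\frac{A^{1/100}}J\ge\frac\Lambda J .
\]
Lemma \ref{lem:spread} then gives \eqref{eq:spread} for $\PP_2$ at $Y(x)$. So $Y(x)$ is spread. The same holds for $X$ and the typical points of $Z^-$.

\emph{Step 4: conclusion.} Apply Proposition \ref{prop:osc} to the conditional expectations of $F^-H^-$ given $X$ and of $F^+H^+$ given $Y$. By \eqref{eq:bil}, the average over the box is at most $Ce^{-m/A}+Ce^{-\delta L/2}$. By \eqref{eq:m}, $m\ge\delta L/(2\log A)$. So this bound, like the discarded error $C\rho^{\epsilon n/8}$, is at most a fixed negative power of $|b|$.
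\end{proof}

\subsection{Contraction of the twisted transfer operators}\label{ss:twist}

\begin{proposition}\label{prop:spec}
\begin{enumerate}
\item There are $\varrho_0<1$ and a disc about $0$ on which
\[
\cL_s^nf=\lambda_s^n\,\nu_s(f)\,\psi_s+O(\varrho_0^n\|f\|)\quad\text{in }\cB .
\]
Here $\lambda_s\in\mathbb C$, $\psi_s\in\cB$ and $\nu_s\in\cB^*$ are holomorphic in $s$, and they satisfy $\cL_s\psi_s=\lambda_s\psi_s$, $\nu_s(\psi_s)=1$, $\lambda_0=1$ and $\lambda_0'=-\bar r<0$.
\item For every $b_0>0$ there are $\sigma_0>0$ and $\varrho_1<1$ such that
\[
\|\cL_s^n\|\le C_{b_0}(1+|s|)^3\varrho_1^n\qquad(|\re s|\le\sigma_0,\ |\im s|\ge b_0,\ n\ge0).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Part (1) follows from Proposition \ref{prop:gap} by analytic perturbation of a simple isolated eigenvalue. We prove (2), with $b=\im s$.

\emph{Large $|b|$.} For $x\in\Sigma$ let $y=(\sigma^{-n}x)^+$. Then
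\[
\cL_s^nf(x^+)=\int_{x_0^-=x_0^+}\frac{e^{-(h+s)r_n(y)}f(y)}{\mu[x_{-n}\dots x_0]}\,d\mu^-(x^-),
\]
and \eqref{eq:Gbase} gives
\[
r_n(y)=\beta_{\eta(x)}(o_{-n},o)=-G(x)+G(\sigma^{-n}x)-\beta_{\xi(x)}(o_{-n},o).
\]
In $G(\sigma^{-n}x)$ and in $f(y)$, replace $x^+$ by a fixed sequence with the same first symbol. By Lemma \ref{lem:reg}(2), this changes them by at most $C\theta^{N_{-n,0}}$ and $\theta^{N_{-n,0}}|f|_*$ respectively. By \eqref{eq:gibbs} and \eqref{eq:rho} we obtain
\[
\cL_s^nf(x^+)=\int_{x_0^-=x_0^+}e^{(h+s)G(x)}F(x^-)\,d\mu^-(x^-)+O\big(e^{Cn|\re s|}|b|\rho^n\|f\|_{(s)}\big),
\]
where $|F|\le Ce^{Cn|\re s|}\|f\|_\infty$. Since $\nu\le C\mu^+$, Proposition \ref{prop:gromov} and duality yield
\[
\|\cL_s^nf\|_1\le Ce^{Cn|\re s|}\big(|b|^{-\alpha}+|b|\rho^n\big)\|f\|_{(s)}.
\]
Take the least $n$ with $\rho^n\le|b|^{-2}$, so that $n\le C\log|b|$. Lemma \ref{lem:LY}, applied twice, gives
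\[
\|\cL_s^{2n}f\|_{(s)}\le Ce^{Cn|\re s|}\big(\|\cL_s^nf\|_1+\rho^n|\cL_s^nf|_*\big)\le C|b|^{C|\re s|-\alpha}\|f\|_{(s)}.
\]
If $|\re s|$ is below a fixed small number and $|b|$ is large, this is at most $|b|^{-\alpha/2}\|f\|_{(s)}$. Write a general exponent as a multiple of $2n$ plus a remainder, and bound the remainder by Lemma \ref{lem:LY}. Since $\|\cdot\|_{(s)}\le\|\cdot\|\le(1+|s|)\|\cdot\|_{(s)}$, part (2) follows for large $|b|$.

\emph{Bounded $b\ne0$.} By compactness and the continuity of $s\mapsto\cL_s$, it suffices to show that $\cL_{ib}$ has spectral radius less than $1$. Choose a point $x_w$ in each cylinder $[w]=[w_0\dots w_n]$, and let $E_nf=f(x_w)$ on $[w]$. The operator $E_n$ has finite rank. By the definition of $d_*$ and by \eqref{eq:rho},
\begin{equation}\label{eq:En}
|E_nf|_*\le|f|_*,\qquad\|f-E_nf\|_1\le C\rho^n|f|_* .
\end{equation}
Lemma \ref{lem:LY} gives $\|\cL_{ib}^n\|\le C_b$ and $\|\cL_{ib}^n(1-E_n)\|\le C_b\rho^n$. So the spectral radius is at most $1$, and the essential spectral radius is at most $\rho$.

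Suppose that $\cL_{ib}f=zf$ with $|z|=1$ and $f\ne0$. Then $\|f\|_1>0$ by Lemma \ref{lem:LY}, and we normalize $\|f\|_1=1$. The two sides of $|f|\le\cL^n|f|$ have the same integral, so they agree almost everywhere. Proposition \ref{prop:gap} shows that $g=f/\psi\in\cB$ has modulus $1$ almost everywhere. Equality in the triangle inequality now forces $e^{-ibr}g=z\,g\circ\sigma$ almost everywhere. Taking $k$-th powers, we get $\|\cL_{ikb}^n(\psi g^k)\|_1=1$ for all $n,k\ge1$. For large $k$ this contradicts the first part of the proof.
\end{proof}

\subsection{Proof of the exponential decay of correlations}\label{ss:corr}
First let $\Phi,\Psi$ have $C^4$ norm at most $1$. Let $H$ be a smooth function equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$, and put $\chi(x,t)=H(t)-H(t-r(x))$. Then $\sum_{n\in\Z}\chi(\sigma^nx,t-r_n(x))=1$, since the sum telescopes. Put $f=\chi\cdot\Phi\circ\varpi$ and $g=\chi\cdot\Psi\circ\varpi$. These functions vanish for $|t|\ge C$. By Lemma \ref{lem:mme},
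\[
\bar r\int\Phi\cdot\Psi\circ g_t\,d\mm=\sum_{n\in\Z}V_n(t),\qquad V_n(t)=\iint f(x,\tau)\,g(\sigma^nx,\tau+t-r_n(x))\,d\tau\,d\mu .
\]
For $t\ge C$ only the terms with $n\ge0$ contribute. Their sum $V$ is bounded and continuous on $\R$, and it vanishes for $t\le-C$. Let a hat denote the transform $\int_\R e^{-st}(\cdot)\,dt$. For $\re s>0$ we have $\widehat V=\sum_{n\ge0}\widehat V_n$, where
\[
\widehat V_n(s)=\int\hat f(x,-s)\,\hat g(\sigma^nx,s)\,e^{-sr_n(x)}\,d\mu(x).
\]

Let $|\re s|\le1$. Three integrations by parts show that $\hat f(\cdot,-s)$ and $\hat g(\cdot,s)$ are $O((1+|s|)^{-3})$. Let $f^{(j)}$ and $g^{(j)}$ be obtained by freezing them at one point of $\Sigma'$ in each cylinder on $[-j,j]$. By Lemma \ref{lem:reg} and \eqref{eq:rho}, the errors in $L^1(\mu)$ are $O((1+|s|)^{-3}\rho^j)$. The functions
\[
F_j=e^{sr_j}\,f^{(j)}\circ\sigma^j,\qquad F_j'=e^{-sr_j}\,g^{(j)}\circ\sigma^j
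\]
depend only on $x^+$ and are holomorphic in $s$. They satisfy $\|F_j\|\le Ce^{Cj}(1+|s|)^{-2}$ and $\|F_j'\|_\infty\le Ce^{Cj}(1+|s|)^{-3}$. The invariance of $\mu$ and the identity $r_n\circ\sigma^j=r_n+r_j\circ\sigma^n-r_j$ give, for all $j,n\ge0$,
\begin{equation}\label{eq:Vn}
\widehat V_n(s)=\int F_j'\,\cL_s^n(\psi F_j)\,d\nu+O\big((1+|s|)^{-6}\rho^je^{Cn|\re s|}\big).
\end{equation}

Near $0$, Proposition \ref{prop:spec}(1) turns this into
\[
\widehat V_n(s)=\lambda_s^na_j(s)+O\big(e^{Cj}\varrho_0^n+\rho^je^{Cn|\re s|}\big),
\]
where $a_j$ does not depend on $n$. Fix a large integer $k$, and use this formula for both $n$ and $n+1$ with $j=\lfloor n/k\rfloor$. On a small enough disc, consecutive terms of the sequence $\lambda_s^{-n}\widehat V_n(s)$ differ by $O(\rho^{n/(2k)})$. So it converges at this rate to a holomorphic function $a(s)$. On a still smaller disc $\mathcal D$, the series $\sum_n(\widehat V_n-\lambda_s^na)$ converges uniformly and $\lambda_s\ne1$ for $s\ne0$. Thus $\widehat V$ extends to $\mathcal D$ as $a(s)/(1-\lambda_s)$ plus a bounded holomorphic function.

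Let $b_0$ be half the radius of $\mathcal D$. Use Proposition \ref{prop:spec}(2) in \eqref{eq:Vn} with $j=\lfloor n/k'\rfloor$, where $k'$ is large, and then decrease $\sigma_0$. We get $\sum_n|\widehat V_n(s)|\le C(1+|s|)^{-2}$, with uniform convergence, for $|\re s|\le\sigma_0$ and $|\im s|\ge b_0$.

So $\widehat V$ is meromorphic in a strip around the imaginary axis, with at most a simple pole at $0$, and it is $O(|s|^{-2})$ at infinity. All bounds are uniform in $\Phi$ and $\Psi$. Moving the line of integration in the inversion formula to $\re s=-\omega_0$, with $\omega_0>0$ small, gives $V(t)=V_\infty+O(e^{-\omega_0t})$ for a constant $V_\infty$. Since $\mm$ is ergodic, $V_\infty=\bar r\int\Phi\,d\mm\int\Psi\,d\mm$.

Finally, a function of $C^{0,\kappa}$ norm $1$ is within $C\varepsilon^\kappa$, in the uniform norm, of a function of $C^4$ norm at most $C\varepsilon^{-4}$. The correlation of two such functions is therefore $O(\varepsilon^\kappa+\varepsilon^{-8}e^{-\omega_0t})$. Taking $\varepsilon=e^{-\omega_0t/(8+\kappa)}$ proves Theorem \ref{main}(1).\qed

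\subsection{Proof of the prime geodesic theorem}\label{ss:count}
If $\sigma^nx=x$, then $\eta(x)$ is the attracting fixed point of $\gamma_n(x)$, so $r_n(x)$ is the translation length of $\gamma_n(x)$. By (S3), it suffices to count periodic $\sigma$-orbits $\mathfrak p$ by their lengths $|\mathfrak p|=r_n(x)$, where $x\in\mathfrak p$ and $n$ is the least period. Put
\[
W_n(s)=\sum_{\sigma^nx=x}e^{-(h+s)r_n(x)},\qquad\zeta(s)=\exp\sum_{n\ge1}\frac{W_n(s)}n\quad(\re s>0).
\]

Let $|\re s|\le1$ and $j=\lfloor n/2\rfloor$. Let $w$ range over the words $w_0\dots w_j$, with points $x_w$ as in \eqref{eq:En}. The sum $\sum_w\cL_s^n1_{[w]}(x_w)$ runs over the sequences $y\in[w]$ with $\sigma^ny=x_w$. These correspond bijectively to the points $x$ with $\sigma^nx=x$, and $x$ agrees with $y$ up to index $n+j$. By Lemma \ref{lem:reg}(1), $|r_n(x)-r_n(y)|\le C\theta^{N(w)}$. Put $f_w=\cL_s^j1_{[w]}$. Then \eqref{eq:gibbs} and \eqref{eq:rho} give
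\[
W_n(s)=\sum_w(\cL_s^{n-j}f_w)(x_w)+O\big((1+|s|)e^{Cn|\re s|}\rho^j\big).
\]
By Lemma \ref{lem:reg}(1) and \eqref{eq:gibbs}, $\sum_w\|f_w\|\le C(1+|s|)e^{Cn|\re s|}$.

Near $0$, Proposition \ref{prop:spec}(1) shows that the sum over $w$ equals
\[
\lambda_s^{n-j}\,\nu_s\big(\cL_s^jE_j\psi_s\big)+O\big(e^{Cn|\re s|}\varrho_0^{n-j}\big).
\]
By \eqref{eq:En} and Lemma \ref{lem:LY}, $\cL_s^jE_j\psi_s=\lambda_s^j\psi_s+O(e^{Cn|\re s|}\rho^j)$ in $\cB$. So $W_n(s)-\lambda_s^n$ decays exponentially on a small disc about $0$. There, $(1-\lambda_s)\zeta(s)$ extends holomorphically and without zeros. Let $b_0$ be half the radius of this disc. By Proposition \ref{prop:spec}(2), after decreasing $\sigma_0$, there is $\varrho_2<1$ with $|W_n(s)|\le C(1+|s|)^4\varrho_2^n$ for $|\re s|\le\sigma_0$ and $|\im s|\ge b_0$. Consequently, for some $\omega_1\in(0,h)$, the function
\[
-\frac{\zeta'(s)}{\zeta(s)}=\sum_{\mathfrak p}\sum_{k\ge1}|\mathfrak p|\,e^{-(h+s)k|\mathfrak p|}
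\]
extends meromorphically to a neighborhood of $\re s\ge-\omega_1$. Its only pole is a simple one at $0$, with residue $1$. By Cauchy's estimate it is $O(|s|^4)$ at infinity in the strip $|\re s|\le\omega_1$.

Let $P(T)$ be the sum of $|\mathfrak p|$ over the pairs $(\mathfrak p,k)$ with $k|\mathfrak p|\le T$. For $0<\varepsilon<1$, let $P_\varepsilon$ be the convolution of $P$ with five copies of the uniform distribution on $[0,\varepsilon]$. Then $P_\varepsilon(T)\le P(T)\le P_\varepsilon(T+5\varepsilon)$, and
\[
P_\varepsilon(T)=\frac1{2\pi i}\int_{\re s=\omega_1}-\frac{\zeta'(s)}{\zeta(s)}\,\frac{e^{(h+s)T}}{h+s}\left(\frac{1-e^{-\varepsilon(h+s)}}{\varepsilon(h+s)}\right)^5ds .
\]
Moving the line to $\re s=-\omega_1$ gives
\[
P_\varepsilon(T)=\frac{e^{hT}}h\big(1+O(\varepsilon)\big)+O\big(\varepsilon^{-5}e^{(h-\omega_1)T}\big).
\]
With $\varepsilon=e^{-\omega_1T/6}$ we obtain $P(T)=e^{hT}/h+O(e^{(h-\omega_1/6)T})$. The pairs with $k\ge2$ contribute at most $CTP(T/2)=O(Te^{hT/2})$. Summation by parts now gives $\pi(T)=\li(e^{hT})+O(e^{(h-\omega_1/6)T})$. Since $h=h_{\rm top}$, Theorem \ref{main}(2) is proved.\qed

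\appendix
\section{}

\subsection{An example that is not Anosov}
Near a simple closed geodesic, a hyperbolic metric has the form $dz^2+\cosh^2z\,d\varphi^2$. Replace $\cosh z$ by a smooth positive convex function $f$ that is constant near $0$ and equals $\cosh z$ near the ends of the collar. The new metric has curvature $-f''/f\le0$ and contains a flat cylinder. Its geodesic flow has a continuum of closed orbits of the same length, so it is neither Anosov nor expansive. Theorem \ref{main} applies to it.

\subsection{Convex cones and Birkhoff's inequality}
Let $\cC$ be a convex cone in a real Banach space, with $0\notin\cC$ and $\cC\cup\{0\}$ closed. The projective distance between $f,g\in\cC$ is
\[
\Theta(f,g)=\log\frac{\inf\{t>0:\ tg-f\in\cC\cup\{0\}\}}{\sup\{t\ge0:\ f-tg\in\cC\cup\{0\}\}}\in[0,\infty].
\]
It is symmetric and satisfies the triangle inequality.

\begin{proposition}[\cite{Bi}; see also \cite{L1,Vi}]\label{prop:birk}
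If a linear map $\mathcal T$ sends $\cC$ to a subset of $\cC$ of diameter $\Delta<\infty$, then $\Theta(\mathcal Tf,\mathcal Tg)\le(1-e^{-\Delta})\,\Theta(f,g)$ for all $f,g\in\cC$.
\end{proposition}

\end{document}
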